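\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\fine}{\hfill$\square$\medskip}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Allen--Cahn Equation and Mean Curvature Flow\\ with Random Initial Data:\\ Convergence to the Majority Phase}
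\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the long-time limit of the parabolic Allen--Cahn equation in $\R^N$, $N\ge2$, for a class of stationary random initial data which includes independent signs on unit cubes. However small the bias in favour of one phase, the solution converges to that phase almost surely. This is the continuum counterpart of the conjecture that zero-temperature Glauber dynamics has threshold $1/2$. The corresponding statement holds for level-set and Brakke flows of unbounded random hypersurfaces. Without bias, and under a smoothness assumption, the solution coarsens forever and every point changes phase infinitely often. The main tool is an almost monotonicity formula for the entropy of a positive Jacobi field, which shows that at time $t$ the interface is flat on the scale $\sqrt t$, up to logarithms.
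\end{abstract}

\section{Introduction}

We study the Allen--Cahn equation
\begin{equation}\label{AC}
\pa_tu^\e=\Delta u^\e-\frac1{\e^2}f(u^\e)\quad\text{in }\R^N\times(0,\infty),
\end{equation}
with the random initial condition
\begin{equation}\label{data}
u^\e(\cdot,0)=\Phi(m+g),\qquad g(x):=\sum_{y\in\Z^N}\chi(x-y)\,\xi_y .
\end{equation}
Here $N\ge2$, the number $\e>0$ is arbitrary, and $f=F'$ with $F(s)=\frac12(1-s^2)^2$. We call $m\in\R$ the \emph{bias}. Throughout the paper we assume:
\[
\left\{\begin{array}{l}
(i)\ \ \text{the $\xi_y$ are independent standard Gaussian variables;}\\
(ii)\ \chi:\R^N\to[0,1]\text{ is Borel, has compact support, is invariant under}\\
\qquad\text{signed permutations of the coordinates, and }\sum_y\chi(\cdot-y)=1\text{ a.e.;}\\
(iii)\ \Phi:\R\to[-1,1]\text{ is odd, nondecreasing and not identically zero.}
\end{array}\right.\leqno(H_0)
\]
For some statements we also require:
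\[
\Phi\in C^1(\R),\quad \Phi'\text{ is bounded.}\leqno(H_1)
\]
If $\chi$ is the indicator of the centred unit cube and $\Phi=\sign$, then \eqref{data} assigns independent signs to the unit cubes. The probability of $+1$ is $p=\Pb(\xi_0>-m)$, which can be any number in $(0,1)$. If $\chi$ is smooth, then $g$ is a smooth Gaussian field, and $\{g=-m\}$ is an unbounded hypersurface with positive area per unit volume.

As $\e\to0$, the energy measures
\[
d\mu^\e_t:=\Big\{\frac\e2|\n u^\e|^2+\frac1\e F(u^\e)\Big\}dx
\]
converge, along subsequences, to a Brakke flow. This was proved by Ilmanen \cite{Ilm1} in Euclidean space and by Pisante and Punzo \cite{PiPu1,PiPu2} in Riemannian manifolds. Convergence to the level-set flow is due to Evans, Soner and Souganidis \cite{ESS}. These results concern bounded time intervals. In \cite{PiPu2} the approximation is proposed as a tool for flowing unbounded hypersurfaces of locally finite area, with the aim of understanding their behaviour as $t\to\infty$, in particular in hyperbolic space.

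In Euclidean space, the long-time behaviour of such interfaces is the problem for which \eqref{AC} was introduced \cite{AC}. The predictions are classical (see \cite{Bray}). If the two phases of a disordered state are equally likely, they form domains which grow forever, at the rate $\sqrt t$. If one phase is favoured, however slightly, it takes over.

Such statements fail for general bounded data, since there are periodic equilibria as well as solutions which do not converge \cite{ER,Pol}. Energy arguments \cite{GS} lead to the set of equilibria, but do not select an element of it. On a bounded convex domain generic solutions tend to $\pm1$ \cite{Hir,CH,Mat}, but the arguments give no control of the time needed as the domain grows. For random data in $\R^N$, the initial stages of the evolution have been analysed in \cite{HLR,GRZ}. The lattice analogue of \eqref{AC} is zero-temperature Glauber dynamics on $\Z^N$. For that model, fixation to $+1$ was proved for $p$ close to $1$ in \cite{FSS}, and for fixed $p>1/2$ and large $N$ in \cite{Mor}. A well-known conjecture, stated in \cite{Mor}, is that $p>1/2$ suffices for every $N\ge2$. One difficulty, shared by \eqref{AC}, is that for $N\ge3$ and small bias both phases percolate initially \cite{CR}.

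\smallskip

In the present paper we prove that the majority phase wins for \eqref{AC}, in every dimension $N\ge2$ and for every nonzero bias. Under $(H_0)$ alone, we show in Theorem \ref{thmAC} that
\begin{equation}\label{main}
\lim_{t\to\infty}\ \sup_{|x|\le\sqrt t}\,|u^\e(x,t)-\sign m|=0\quad\text{almost surely, if } m\ne0 .
\end{equation}
Our estimates allow $\e$ to tend to zero slowly as the time grows. This yields the sharp-interface version (Theorem \ref{thmMCF}): if $\chi$ is Lipschitz and $m>0$, then almost surely every level-set flow and every integral Brakke flow starting in $\{g\le-m\}$ misses the ball $B_{\sqrt t}$ at all large times $t$.

The case $m=0$ is different. Under $(H_1)$ we show in Theorem \ref{thmzero} that the energy per unit volume tends to zero, so the solution does not freeze. However, every point changes phase infinitely often. We also obtain two one-sided forms of the $\sqrt t$ law: the mean square curvature of the interface is at most of order $(\log t)/t$, in a time-averaged sense, and the energy per unit volume cannot decay much faster than $t^{-1/2}$. To our knowledge, neither \eqref{main} for small bias nor the decay of the energy for $N\ge2$ was known.

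\smallskip

The proof of \eqref{main} plays two facts against each other. The first is that the interface must be flat. The derivative $\psi=\pa_mu^\e$ is a positive solution of the linearized equation, and Gaussian integration by parts shows that it grows at most polynomially in time. On the other hand, curvature forces $\psi$ to grow. We express this by an almost monotonicity formula for the integral of $\log(\psi/(1-(u^\e)^2))$ against $\mu^\e_t$. Consequently, if any interface is left at time $t$, then many of its planar sections contain a nearly straight curve of the minority phase, of length $\sqrt t$ up to logarithms.

The second fact is that such curves are improbable. In a plane, crossings of a square in perpendicular directions by opposite phases exclude each other. Hence the bias at which the negative phase stops crossing has nonpositive mean. After averaging over translates of the square, this threshold is sharply concentrated.

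Several ingredients have a history. Taking the logarithm of a positive Jacobi field goes back to \cite{FCS}, and the stability inequality for semilinear equations to \cite{SZ}. The growth of the separation between flows is used in \cite{CCMS,BK}. The change of variable $\artanh u$ and the comparison through distance functions come from \cite{Ilm1,ESS,BSS}. Our concentration argument is Talagrand's \cite{Tal} (see also \cite{Cha}), with the averaging device of \cite{BKS}. Crossing thresholds were treated in this way in \cite{Riv,MRV}. The new points are the almost monotonicity formula and its use to reduce an $N$-dimensional dynamical question to planar duality.

\smallskip

Finally, we mention what is not proved here. For $m=0$ our upper bound on the energy per unit volume is $C/\log t$, not the predicted $Ct^{-1/2}$. We do not treat the lattice model or hyperbolic space, since the proof relies on Bochner's formula in flat space and on Euclidean symmetries.

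\section{Mathematical background: rescaling, periodic solutions, weak set flows, hypercontractivity}\label{back}

In this section we fix the normalizations and collect some standard facts.

Put $\lambda=1/\e$ and $g_\lambda(x)=g(x/\lambda)$. The function $u(x,t)=u^\e(x/\lambda,t/\lambda^2)$ solves
\begin{equation}\label{eq}
u_t=\Delta u+2u(1-u^2),
\end{equation}
with datum $\Phi(m+g_\lambda)$. By a \emph{solution} we mean the bounded solution of \eqref{eq} with a Borel datum taking values in $[-1,1]$. Solutions take values in $[-1,1]$ and obey the comparison principle. They are smooth for $t>0$, and for $t\ge1/4$ each derivative is bounded by a dimensional constant. The linearized equation is
\begin{equation}\label{lin}
\psi_t=\Delta\psi+(2-6u^2)\psi,\qquad -4\le2-6u^2\le2 .
\end{equation}
We write $p_t$ for the heat kernel.

We fix $\lambda_0>0$ and introduce a large time parameter $T$. We always assume
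\begin{equation}\label{range}
\lambda_0\le\lambda\le(\log T)^2,\qquad\text{and set}\quad\Lambda:=\lambda^2\log T .
\end{equation}
Thus $\lambda_0^2\log T\le\Lambda\le(\log T)^5$. Under $(H_0)$ and $(H_1)$ there are an open interval $J$ and $c_0>0$ with $\Phi'\ge c_0$ on $J$. Outside the three theorems, the positive constants $C,c$ and the meaning of ``$T$ large'' depend only on $N,\chi,m,\lambda_0,J,c_0$.

\begin{lemma}\label{basic}
$(i)$ For every solution, $t\ge1$ and $|x-y|\le1$, we have
\[
1\pm u(y,t)\le C\big(1\pm u(x,t)\big)^{1/2},\qquad |\n u|^2+u_t^2\le C(1-u^2).
\]
$(ii)$ Let $T$ be large. If the data of two solutions agree on $B_{T^2/3}$, then the solutions, and their spatial derivatives up to order two, differ by at most $e^{-T}$ on $B_{T^2/6}\times[1,4T]$.
\end{lemma}

\noindent{\it Proof.} $(i)$ The function $v=1\pm u\in[0,2]$ solves $v_t=\Delta v+bv$ with $|b|\le4$. For $s\in[1/2,1]$ and $|x-y|\le1$ we have $p_s(y-\zeta)\le Cp_1(x-\zeta)e^{|x-\zeta|/2}$. By the Cauchy--Schwarz inequality and $v^2\le2v$,
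\[
v(y,t-1+s)\le C\,p_s*v(\cdot,t-1)(y)\le C\big(p_1*v(\cdot,t-1)(x)\big)^{1/2}\le Cv(x,t)^{1/2}.
\]
Interior Schauder estimates then give $|\n u|+|u_t|\le Cv^{1/2}$ at $(x,t)$, for both choices of sign.

$(ii)$ The difference $v$ satisfies $|v|_t\le\Delta|v|+2|v|$. Hence $|v|\le Ce^{8T-cT^3}$ on $B_{T^2/5}\times[0,4T]$. Interior estimates bound the derivatives.\fine

Choose an odd integer $n_0$ with $T^2\le\lambda n_0\le2T^2$. Keep the variables $\xi_y$ with $|y|_\infty<n_0/2$, and extend them $n_0$-periodically. We call the corresponding solution the \emph{periodic solution}. It depends on $n_0^N\le CT^{2N}$ Gaussian variables, and for $T$ large its datum agrees with $\Phi(m+g_\lambda)$ on $B_{T^2/3}$. We regard it as a function either on $\R^N$ or on the torus $\mathbb T=\R^N/\lambda n_0\Z^N$. In Sections \ref{jac}--\ref{cross}, $u$ is the periodic solution, $(H_1)$ is assumed, and $T$ is large.

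\smallskip

A \emph{weak set flow} is a closed set $K\subset\R^N\times[0,\infty)$ with the following property. Suppose that $\varphi$ is smooth and $\varphi|_K$ has a local maximum at a point with $t>0$. Then at that point
\begin{equation}\label{wsf}
\varphi_t-\Delta\varphi+\n^2\varphi(\nu,\nu)\ge0
\end{equation}
for some unit vector $\nu$, which equals $\n\varphi/|\n\varphi|$ if $\n\varphi\ne0$. This says that the indicator of $K$ is a viscosity subsolution of the level-set equation. The closed sublevel and superlevel sets of a continuous viscosity solution are weak set flows, and so is the space-time support of an integral Brakke flow \cite{BSS,Ilm2,AS,HW}. We write $K_t$ for the time slices.

\smallskip

Finally, let $O_s$ be the Ornstein--Uhlenbeck semigroup of a finite-dimensional standard Gaussian measure. For Lipschitz $Y$ and bounded $Z$ we have (see \cite{Nel,Cha})
\begin{equation}\label{OU}
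\Var Y=2\int_0^\infty e^{-2s}\sum_j\|O_s\pa_jY\|_2^2\,ds,\qquad\|O_sZ\|_2\le\|Z\|_{1+e^{-2s}} .
\end{equation}

\section{A positive Jacobi field of slow growth}\label{jac}

Near an unstable equilibrium, positive solutions of \eqref{lin} grow exponentially. The next lemma shows that for random data this is very unlikely.

\begin{lemma}\label{lemjac}
There is an event $\Omega_T$ with $\Pb(\Omega_T)\ge1-T^{-10}$ on which $|u|<1$ for $t>0$, and \eqref{lin} has a smooth periodic solution $\psi$ with
\[
1-u^2\le\psi\le e^{C\Lambda}\quad\text{in }\R^N\times[1,2T].
\]
\end{lemma}

\noindent{\it Proof.} {\it Step} 1. Since $\sum_y\chi(\cdot-y)=1$, we have $\tilde\psi:=\pa_mu=\sum_y\pa_{\xi_y}u$. This function solves \eqref{lin} with datum $\Phi'(m+g_\lambda)\ge0$. Gaussian integration by parts gives
\[
\Ex\,\tilde\psi(x,t)=\Ex\Big[u(x,t)\sum_y\xi_y\Big]\le n_0^{N/2}.
\]
Hence $Z:=\int_0^{2T}\!\int_{\mathbb T}\tilde\psi$ has mean at most $CT^{3N+1}$. For $t\in[1,2T]$, average the inequality $\tilde\psi(\cdot,t)\le e^2p_s*\tilde\psi(\cdot,t-s)$ over $s\in[1/2,1]$. This gives $\tilde\psi\le CZ$. By Markov's inequality, $\tilde\psi\le T^{3N+12}$ on $\R^N\times[1,2T]$ outside an event of probability $CT^{-11}$.

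{\it Step} 2. Call a cell $\lambda(y+[0,1]^N)$ \emph{active} if $m+\xi_{y'}\in J$ for all the variables on which $g_\lambda$ depends in that cell. On an active cell $m+g_\lambda\in J$ a.e., by convexity. A cell is active with probability at least $c$, and cells at distance at least $C\lambda$ are independent. Since $N\ge2$, a ball of radius $A\lambda\sqrt{\log T}$, with $A$ large, contains at least $cA^2\log T$ independent cells. Fix $A$ so large that, outside an event of probability $T^{-11}$, every point is within distance $2A\sqrt\Lambda$ of an active cell.

In that case the datum is not a.e.\ equal to $1$ or to $-1$, so $|u|<1$ for $t>0$. Moreover
\[
\tilde\psi(\cdot,1)\ge e^{-4}p_1*\Phi'(m+g_\lambda)\ge e^{-C\Lambda}.
\]
Let $\Omega_T$ be the intersection of the good events of Steps 1 and 2. On $\Omega_T$, a multiple $\psi$ of $\tilde\psi$ satisfies $\psi(\cdot,1)\ge1+|\n u(\cdot,1)|$ and $\psi\le e^{C\Lambda}$ for $t\in[1,2T]$.

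{\it Step} 3. Directional derivatives of $u$ solve \eqref{lin}, so $|\n u|\le\psi$ for $t\ge1$. Set
\begin{equation}\label{not}
h:=1-u^2,\qquad z:=\artanh u,\qquad G:=|\n z|^2,\qquad P:=1-G .
\end{equation}
Then $u_t=hz_t$ and $\n u=h\n z$, and \eqref{eq} becomes
\begin{equation}\label{zeq}
z_t=\Delta z+2uP .
\end{equation}
The function $q=\psi/h$ solves the linearization of \eqref{zeq}, namely
\begin{equation}\label{qeq}
q_t=\Delta q-4u\n z\cdot\n q+2hPq .
\end{equation}
Since $G\le q^2$, the last term is at least $2h(1-q^2)q$. As $q(\cdot,1)\ge1$, the maximum principle on $\mathbb T$ gives $q\ge1$.\fine

\section{Almost monotonicity formula}\label{mono}

In this section we turn the bound on $\psi$ into a bound on the curvature of the interface. We work on $\Omega_T$ and keep the notation \eqref{not}. The energy density is
\[
E:=\tfrac12|\n u|^2+F(u)=\tfrac12h^2(1+G).
\]
We localize with the weight $\omega(x):=\exp\big(-\sqrt{1+|x|^2/T}\big)$, which satisfies $|\n\omega|\le\omega/\sqrt T$. With all integrals over $\R^N$, define
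\[
\cE(t):=\int\omega E,\qquad \cV(t):=\int\omega u_t^2,\qquad \cD(t):=\int\omega\big(h^2|\n^2z|^2+h^3P^2\big),
\]
and $\cE_+:=\cE+1/T$. For a single transition layer, $z$ is close to the signed distance from the interface. Thus $\cD/\cE$ measures the mean square curvature.

\begin{proposition}\label{curv}
For $t\ge1$ we have
\begin{equation}\label{en}
|\cE'+\cV|\le\tfrac12\cV+\cE/T .
\end{equation}
Furthermore, on $\Omega_T$,
\begin{equation}\label{curv1}
\int_T^{2T}\cD\,dt\le C\Lambda\,\cE_+(T),\qquad\int_T^{2T}\frac{\cD+\cV}{\cE_+}\,dt\le C\Lambda^2 .
\end{equation}
\end{proposition}

The proof rests on the following pointwise identity.

\begin{lemma}\label{ident}
Let $w:=\log(\psi/h)$. Then
\begin{equation}\label{id}
\begin{split}
\pa_t\big(Ew+\tfrac12h^2P\big)={}&\di\big(E\n w+wu_t\n u-\tfrac12h^2\n G\big)\\
&+E|\n w|^2-\tfrac12h^2\n G\cdot\n w+h^2|\n^2z|^2+h^3P^2\\
&+hu_t\Delta z-u_t\n u\cdot\n w-(1+w)u_t^2 .
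\end{split}
\end{equation}
\end{lemma}

\noindent{\it Proof.} We have $\n h^2=-4uh^2\n z$ and $\pa_th^2=-4uh^2z_t$. Hence \eqref{qeq} can be written as $w_t=h^{-2}\di(h^2\n w)+|\n w|^2+2hP$. Since $1+G=P+2G$, it follows that
\begin{equation}\label{id1}
Ew_t=\di(E\n w)-\tfrac12h^2\n G\cdot\n w+E|\n w|^2+h^3P^2+2h^3GP .
\end{equation}
The energy identity $E_t=\di(u_t\n u)-u_t^2$ gives
\begin{equation}\label{id2}
wE_t=\di(wu_t\n u)-u_t\n u\cdot\n w-wu_t^2 .
\end{equation}
By \eqref{zeq} and Bochner's formula,
\[
h^2G_t=\di(h^2\n G)-2h^2|\n^2z|^2+4h^3GP .
\]
Using \eqref{zeq} once more,
\[
\tfrac12h^2G_t=-\tfrac12\pa_t(h^2P)-2uPh^2z_t=-\tfrac12\pa_t(h^2P)-u_t^2+hu_t\Delta z .
\]
The last two formulas give
\[
2h^3GP=h^2|\n^2z|^2-\tfrac12\di(h^2\n G)-\tfrac12\pa_t(h^2P)-u_t^2+hu_t\Delta z .
\]
Insert this in \eqref{id1} and add \eqref{id2}.\fine

\noindent{\it Proof of Proposition \ref{curv}.} {\it Step} 1. We have $\cE'+\cV=-\int u_t\n u\cdot\n\omega$ and $|\n u|^2\le2E$, which gives \eqref{en}. Since $1/T\le\cE_+\le CT^{N/2}$, it follows that
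\begin{equation}\label{en2}
\sup_{[T,2T]}\cE_++\int_T^{2T}\cV\,dt\le C\cE_+(T),\qquad\int_T^{2T}\frac{\cV}{\cE_+}\,dt\le C\log T .
\end{equation}

{\it Step} 2. Define the entropy
\[
\cS(t):=\int\omega\big(Ew+\tfrac12h^2P\big).
\]
Multiply \eqref{id} by $\omega$ and integrate by parts. This is legitimate because the other factors are smooth and periodic. Since $|\n G|\le2\sqrt G\,|\n^2z|$ and $h^2G\le2E$, the main cross term satisfies
\[
\tfrac12h^2|\n G||\n w|\le\tfrac34E|\n w|^2+\tfrac23h^2|\n^2z|^2 .
\]
For the remaining terms we use $w\ge0$ and
\begin{gather*}
|u_t\n u\cdot\n w|\le\tfrac18E|\n w|^2+4u_t^2,\qquad|hu_t\Delta z|\le\tfrac1{12}h^2|\n^2z|^2+3Nu_t^2,\\
E|\n w||\n\omega|\le\omega\big(\tfrac18E|\n w|^2+2E/T\big),\qquad w|u_t||\n u||\n\omega|\le\omega w\,(u_t^2+E/T),\\
\tfrac12h^2|\n G||\n\omega|\le\omega\big(\tfrac1{12}h^2|\n^2z|^2+6E/T\big).
\end{gather*}
We obtain the \emph{almost monotonicity formula}
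\begin{equation}\label{amf}
\cS'\ge\tfrac16\cD-C\int\omega\,(1+w)\big(u_t^2+E/T\big).
\end{equation}

{\it Step} 3. By Lemma \ref{lemjac}, $0\le w\le C\Lambda+\log(1/h)$ for $t\in[T,2T]$. Where $h\ge T^{-N-4}$ we thus have $w\le C\Lambda$. By Lemma \ref{basic}$(i)$, $E+u_t^2\le Ch$. So the set where $h<T^{-N-4}$ contributes at most $CT^{-2}$ to $\int\omega(E+u_t^2)\log(1/h)$. Since also $\frac12h^2|P|\le E$, we find
\[
|\cS|\le C\Lambda\,\cE_+,\qquad\cS'\ge\tfrac16\cD-C\Lambda\big(\cV+\cE_+/T\big).
\]
Integrating and using \eqref{en2} gives the first bound in \eqref{curv1}. By \eqref{en} we also have
\[
\Big(\frac{\cS}{\cE_+}\Big)'\ge\frac{\cD}{6\cE_+}-C\Lambda\Big(\frac{\cV}{\cE_+}+\frac1T\Big).
\]
The second bound follows from \eqref{en2} and $\log T\le C\Lambda$.\fine

From now on we fix
\begin{equation}\label{delta}
\delta:=C_1\Lambda/\sqrt T .
\end{equation}
We choose the constant $C_1$ so large that $\delta\ge T^{-1/2}$ and that, on $\Omega_T$,
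\begin{equation}\label{good}
\big|\{t\in[T,2T]:\ \cD+\cV\le\tfrac14\delta^2\cE_+\}\big|\ge T/2 .
\end{equation}

The next lemma says that, when $\cD+\cV$ is small, the energy can be read off from any band of values of $z$.

\begin{lemma}\label{flux}
Put $\cR:=\sqrt{\cE(\cD+\cV)}+\cE/\sqrt T$. Then
\begin{equation}\label{P}
\int\omega h^2P^2\le C(\cD+\cV).
\end{equation}
If $\ell\ge2$, and $\beta:\R\to[0,2]$ is smooth, supported in $[-\ell,\ell]$ and satisfies $\int\beta=\int\sech^4=4/3$, then
\begin{equation}\label{band}
\Big|\cE-\int\omega\,\beta(z)\Big|\le Ce^{4\ell}\cR .
\end{equation}
\end{lemma}

\noindent{\it Proof.} Since $h+u^2=1$, equation \eqref{zeq} gives $h^2P^2=h^3P^2+\frac14h^2(z_t-\Delta z)^2$. This proves \eqref{P}. As $h^2\le2E$, we also get $\int\omega h^2|P|\le C\cR$.

Let $\eta(r):=\int_{-\infty}^r(\sech^4-\beta)$. Then $|\eta|+\beta\le Ce^{4\ell}\sech^4$, and $\sech^4z=h^2$. From $\int\di(\omega\eta(z)\n z)=0$ we obtain
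\[
\Big|\int\omega\big(h^2-\beta(z)\big)G\Big|\le Ce^{4\ell}\int\omega h^2\big(|\Delta z|+\sqrt{G/T}\big)\le Ce^{4\ell}\cR .
\]
Now use $h^2G=E-\frac12h^2P$ and $\beta(z)G=\beta(z)-\beta(z)P$.\fine

\section{Straight curves in the negative phase}\label{curves}

The result of this section is deterministic. It shows that an interface with small mean square curvature produces crossings of large squares in many parallel planes.

A \emph{marked square} is a closed square lying in a plane parallel to a coordinate $2$-plane, together with a pair of opposite sides. It is \emph{crossed} at time $t$ if the marked sides are joined by a path in the square along which $u(\cdot,t)<0$. For a small constant $c_1$, to be chosen below, put
\[
\rho:=c_1/\delta,\qquad k:=\lfloor\rho/(10\lambda)\rfloor,\qquad R_1:=(N+3)\sqrt T\log T .
\]
By \eqref{range} and \eqref{delta},
\begin{equation}\label{sizes}
T^{1/4}\le k<n_0,\qquad\rho\le\sqrt T,\qquad R_1/\rho\le C(\log T)^6 .
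\end{equation}
A \emph{test family} is specified by the following data:
\begin{itemize}
\item a pair of coordinates, and the values $x'\in\R^{N-2}$ of the remaining ones, which together determine a plane;
\item an angle $\alpha\in\{0,\pi/4,\pi/2,3\pi/4\}$;
\item a point $y_0\in\lambda k\Z^2$ with $|y_0|\le2R_1$.
\end{itemize}
The family consists of the $k^2$ squares of side $2\rho$ in that plane with centres $y_0+\lambda y$, $y\in\{0,\dots,k-1\}^2$, and with marked sides orthogonal to $(\cos\alpha,\sin\alpha)$. It is \emph{crossed} if all its squares are. When $N=2$, we give the point $\R^0$ measure one.

\begin{proposition}\label{straight}
If $c_1$ is small enough, the following holds on $\Omega_T$. Suppose that at a time $t\in[T,2T]$
\[
\cE\ge\frac1{3T},\qquad\cD+\cV\le\delta^2\cE .
\]
Then there are a pair of coordinates and a set $A\subset\{|x'|\le R_1\}$ with $|A|\ge c\rho^{N-2}$, such that for each $x'\in A$ the corresponding plane contains a test family crossed at time $t$.
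\end{proposition}

\noindent{\it Proof.} {\it Step} 1. Fix $\beta$ as in Lemma \ref{flux}, supported in $(-2,-1)$. In the band $\{-2\le z\le-1\}$ we have $h\ge c$, $|\n z|\le C$ and $u<0$. Since $\cR\le2\delta\cE$, \eqref{P} and \eqref{band} give
\[
\int_{\{|P|\le1/2\}}\omega\beta(z)\ge(1-C\delta)\,\cE\ge\tfrac12\cE .
\]
Where $|P|\le1/2$, one of the $2N$ numbers $\pm\pa_iz$ is at least $(2N)^{-1/2}$. Fix $\Gamma\in C^\infty_c(\R^N;[0,1])$ which is supported in $\{p_1\ge(4N)^{-1/2}\}$ and equals $1$ on $\{|p|^2\le3/2,\ p_1\ge(2N)^{-1/2}\}$. Put $b:=\omega\beta(z)\Gamma(\n z)$. After relabelling and reflecting the coordinates, we have
\begin{equation}\label{mass}
\int b\,\pa_1z\ge c\,\cE .
\end{equation}
We work in the planes $(x_1,x_2)$ and write $x'=(x_3,\dots,x_N)$.

{\it Step} 2. The field $X=(-\pa_2z,\pa_1z,0,\dots,0)$ is smooth, periodic and divergence free. Its flow $\phi_s$ preserves volume, the function $z$ and the coordinates $x'$. Let $\ell:=8\sqrt N\rho$, which is at most $\sqrt T$ if $c_1$ is small. Put
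\[
I(x):=\int_{-\ell}^{\ell}|\n^2z|(\phi_s(x))\,ds .
\]
In the band, $\omega$ changes by a bounded factor along these trajectories. By Fubini's theorem and the Cauchy--Schwarz inequality,
\[
\int\omega\beta(z)\,I\le C\ell\int\omega\beta(z)|\n^2z|\le C\ell\sqrt{\cE\cD}\le Cc_1\cE .
\]
Call $x$ \emph{good} if $b(x)>0$, $I(x)<1/100$ and $|x|<R_1$. We have $\int_{\{|x|\ge R_1\}}\omega\le T^{-2}\le3\cE/T$. Hence, if $c_1$ is small, the good points carry at least half of the integral in \eqref{mass}. Let $A$ be the projection of the set of good points to $\R^{N-2}$. It is an open set.

{\it Step} 3. We show that $A$ is large. This is clear if $N=2$. For $N\ge3$, let
\[
\kappa(x'):=\int_{\R^2}b\,\pa_1z\,dx_1dx_2\ \ge0 .
\]
For $j\ge3$, an integration by parts in $x_1$ gives
\[
\pa_j\kappa=\int_{\R^2}(\pa_jb\,\pa_1z-\pa_1b\,\pa_jz)\,dx_1dx_2 .
\]
The terms containing $\beta'$ cancel. Therefore
\[
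\int|\n\kappa|\le C\int\omega\beta(z)\big(|\n^2z|+T^{-1/2}\big)\le C\delta\cE\le C\delta\int\kappa .
\]
By the H\"older and Sobolev inequalities in $\R^{N-2}$ (or by $\sup\kappa\le\int|\kappa'|$ if $N=3$),
\[
\tfrac12\int\kappa\le\int_A\kappa\le C|A|^{1/(N-2)}\int|\n\kappa|\le C\delta\,|A|^{1/(N-2)}\int\kappa .
\]
Thus $|A|\ge c\rho^{N-2}$.

{\it Step} 4. Let $x$ be good and put $v(s):=X(\phi_s(x))$. Then $|v'|\le|\n^2z|\,|v|$, so Gronwall's lemma gives
\[
|v(s)-v(0)|\le|v(0)|/50\qquad\text{for }|s|\le\ell .
\]
Also $\ell|v(0)|\ge4\rho$. Choose the angle $\alpha$ so that $v(0)$ makes an angle of at most $\pi/8$ with the axis of direction $(\cos\alpha,\sin\alpha)$. Then the curve $\{\phi_s(x):|s|\le\ell\}$ is a graph over this axis with slope at most $1/2$. It extends at least $3\rho$ along the axis on each side of $x$, and $u<0$ on it.

Consider a square of side $2\rho$ in the same plane, with marked sides orthogonal to the axis and centre within $\rho/4$ of $x$. Between the lines containing the marked sides, the curve stays within $\frac12\cdot\frac54\rho+\frac14\rho<\rho$ of the midline of the square. So the square is crossed. Finally, let $y_0$ be a point of $\lambda k\Z^2$ nearest to $(x_1,x_2)$. All the centres of the resulting test family are within $\frac52\lambda k\le\rho/4$ of $x$, so this family is crossed.\fine

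\section{Improbability of planar crossings}\label{cross}

We now show that a positive bias makes crossed test families rare. The only properties of the equation used here are comparison and symmetry.

\begin{proposition}\label{rare}
Let $m>0$. For each $t>0$ and each test family, the probability that it is crossed at time $t$ is at most $C\exp(-cm\sqrt{\log T})$.
\end{proposition}

We need a concentration lemma of Talagrand type. We include its short proof.

\begin{lemma}\label{conc}
Let $\Theta$ be a Lipschitz function of finitely many independent standard Gaussian variables, and let $n\ge2$. Suppose that
\[
\sum_j|\pa_j\Theta|\le1\ \text{ a.e.},\qquad\Ex|\pa_j\Theta|\le1/n\ \text{ for all }j .
\]
Then $\Pb(\Theta\ge\Ex\Theta+r)\le C\exp(-cr\sqrt{\log n})$ for all $r>0$, with absolute constants.
\end{lemma}

\noindent{\it Proof.} Let $Y$ be either $\Theta$ or a truncation $\min\{(\Theta-a)_+,b\}$, and put $I_j:=\Ex|\pa_jY|\le1/n$. Since $|\pa_jY|\le1$, for $p=1+e^{-2s}$ we have $\|\pa_jY\|_p^2\le I_j^{2/p}\le I_j\,n^{-\tanh s}$. By \eqref{OU},
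\[
\Var Y\le\frac{C_2}{\log n}\sum_jI_j .
\]
For $Y=\Theta$, this shows that a median of $\Theta$ is within $C/\sqrt{\log n}$ of the mean. For the truncation, $\sum_jI_j\le\Pb(\Theta>a)$. If $a$ is at least the median, then also $\Var Y\ge\frac12b^2\,\Pb(\Theta\ge a+b)$. With $b=2\sqrt{C_2/\log n}$ we get $\Pb(\Theta\ge a+b)\le\frac12\Pb(\Theta>a)$. Iterating this inequality proves the lemma.\fine

\noindent{\it Proof of Proposition \ref{rare}.} {\it Step} 1. For a marked square $S$, define
\[
\theta_S(\xi):=\sup\{m'\in\R:\ S\text{ is crossed at time $t$ when the bias is }m'\}.
\]
If $\Phi(s_0)>0$, then $|\theta_S|\le s_0+\max_y|\xi_y|$. By comparison, $S$ is crossed for every $m'<\theta_S$, and $\theta_S$ is nonincreasing in each $\xi_y$. Adding a constant to all the $\xi_y$ subtracts the same constant from $\theta_S$. Hence $\theta_S$ is $1$-Lipschitz for the maximum norm, and
\begin{equation}\label{prob}
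-\pa_j\theta_S\ge0,\qquad\sum_j(-\pa_j\theta_S)=1\quad\text{a.e.}
\end{equation}

{\it Step} 2. Let $S$ belong to the test family, and let $S'$ be the same square with the other pair of sides marked. If $m'<\theta_S(\xi)$, there is a negative path joining the marked sides of $S$. It meets every path in the square joining the marked sides of $S'$, so none of these is positive. Since $\Phi$ and $f$ are odd, $S'$ is not crossed for the variables $-\xi$ and the bias $-m'$. Therefore
\[
\theta_S(\xi)+\theta_{S'}(-\xi)\le0 .
\]
The quarter turn about the centre of $S$, acting in the two chosen coordinates, preserves the lattice $\lambda\Z^N$ and the periods. It also exchanges $S$ and $S'$. By $(H_0)$, the two terms above have the same law. Hence $\Ex\theta_S\le0$.

{\it Step} 3. Let $\Theta$ be the average of $\theta_S$ over the $n=k^2$ squares of the family. Then $\Ex\Theta\le0$, and $\sum_j|\pa_j\Theta|=1$ a.e.\ by \eqref{prob}. The squares are translates of one of them, say $S_0$, by lattice vectors which are distinct modulo the periods. By translation invariance, $\Ex|\pa_j\Theta|$ is the average of $n$ distinct terms of the sum $\sum_i\Ex|\pa_i\theta_{S_0}|=1$. So it is at most $1/n$.

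If the family is crossed at bias $m$, then $\Theta\ge m$. Since $n\ge\sqrt T$, Lemma \ref{conc} gives the conclusion.\fine

\section{Convergence to the majority phase}\label{major}

We are ready to state the main result.

\begin{theorem}\label{thmAC}
Let $N\ge2$, $\e>0$ and $m\ne0$, and assume $(H_0)$. Let $u^\e$ solve \eqref{AC}--\eqref{data}. Then there is $c>0$ such that, for all large $T$, with probability at least $1-\exp(-c\sqrt{\log T})$,
\[
|u^\e(x,t)-\sign m|\le t^{-c}\quad\text{for all }t\ge T\text{ and }|x|\le\sqrt t .
\]
In particular, \eqref{main} holds.
\end{theorem}

The theorem follows from the next proposition, which is uniform in $\lambda$.

\begin{proposition}\label{block}
Assume $(H_0)$, $(H_1)$, \eqref{range} and $m>0$, and let $T$ be large. With probability at least $1-\exp(-c\sqrt{\log T})$, every solution of \eqref{eq} whose datum equals $\Phi(m+g_\lambda)$ on $B_{T^2/3}$ satisfies
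\[
u\ge1-T^{-c}\quad\text{in }B_{\frac13\sqrt T\log T}\times[2T,4T].
\]
\end{proposition}

\noindent{\it Proof.} By Lemma \ref{basic}$(ii)$, it is enough to consider the periodic solution. Denote by $p_T$ the bound in Proposition \ref{rare}.

{\it Step} 1. Let $n(t,x')$ be the number of test families with transverse coordinates $x'$ which are crossed at time $t$, and set
\[
Z:=\int_T^{2T}\!\!\int_{\{|x'|\le R_1\}}n(t,x')\,dx'\,dt .
\]
For each $x'$ there are at most $C(R_1/\rho)^2$ test families. Hence
\[
\Ex Z\le CTR_1^{N-2}(R_1/\rho)^2p_T .
\]
Suppose that $\Omega_T$ occurs and $\cE(2T)\ge1/T$. By \eqref{en}, on $[T,2T]$ we have $\cE\ge1/(3T)$, and so $\cE_+\le4\cE$. By \eqref{good}, Proposition \ref{straight} applies on a set of times of measure at least $T/2$. Therefore $Z\ge cT\rho^{N-2}$. Markov's inequality and \eqref{sizes} give
\[
\Pb\big(\cE(2T)\ge1/T\big)\le T^{-10}+C(\log T)^{6N}p_T .
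\]

{\it Step} 2. Suppose that $\cE(2T)<1/T$. By \eqref{en}, $\cE\le C/T$ on $[2T,4T]$. On the ball of radius $\frac12\sqrt T\log T$ we have $\omega\ge cT^{-1/2}$, so the integral of $h^2$ over this ball is at most $CT^{-1/2}$. Since $h$ is uniformly Lipschitz, it follows that $h\le T^{-c}$ in the cylinder of the statement.

In particular $u$ has constant sign in that cylinder. If the sign is negative, then the test families with $x'=0$ and $y_0=0$ are crossed at time $2T$. This has probability at most $p_T$. Otherwise $1-u\le h\le T^{-c}$.

The total probability of failure is at most $T^{-10}+C(\log T)^{6N}p_T$. This is less than $\exp(-c\sqrt{\log T})$ for a smaller $c$ and $T$ large.\fine

\noindent{\it Proof of Theorem \ref{thmAC}.} By symmetry we may take $m>0$. Let $\Phi_1$ be the convolution of $\Phi$ with a smooth even probability density supported in $[-m/2,m/2]$. Then $\Phi_1$ satisfies $(H_0)$ and $(H_1)$, and $\Phi_1(s+m/2)\le\Phi(s+m)$ for all $s$. By comparison, we may therefore assume $(H_1)$.

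Apply Proposition \ref{block} with $\lambda=\lambda_0=1/\e$ and $T=2^j$, $j\ge j_0$. The failure probabilities sum to at most $\exp(-c\sqrt{j_0})$, for a smaller $c$ and $j_0$ large. The corresponding cylinders cover $\{t\ge2^{j_0+1},\ |x|\le\sqrt t\}$. Undoing the rescaling gives the result.\fine

\section{Mean curvature flow}\label{mcf}

In this section we transfer the result to the sharp-interface problem. No regularity or uniqueness of the flow is needed.

\begin{theorem}\label{thmMCF}
Let $N\ge2$ and $m>0$. Assume $(H_0)(i)$--$(ii)$, and let $\chi$ be Lipschitz. Almost surely there is a time $t_0<\infty$ such that every weak set flow $K$ with $K_0\subset\{g\le-m\}$ satisfies
\[
K_t\cap B_{\sqrt t}=\emptyset\quad\text{for all }t\ge t_0 .
\]
\end{theorem}

We use the following version of the comparison in \cite{ESS}, which is valid for exponentially long times.

\begin{lemma}\label{comp}
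Let $K$ be a weak set flow, $b\ge3$ and $a:=\tanh b$. Let $u$ solve \eqref{eq} with a continuous datum $u_0$ such that $|u_0|\le a$. Suppose that $u_0=-a$ outside a compact set, and also on $\{\dist(\cdot,K_0)\le2b+1\}$. Then $u<0$ at all points of $K$ with $t<t_*:=\frac13e^{2b-4}$.
\end{lemma}

\noindent{\it Proof.} Put $V(r,t):=\tanh(\log\cosh r-b+t/t_*)$, so that $V\ge-a$. We claim that
\begin{equation}\label{claim}
u(x,t)\le V(|x-y|,t)\quad\text{for all }x\in\R^N,\ (y,t)\in K,\ t<t_* .
\end{equation}
Taking $x=y$ then gives $u\le\tanh(1-b)<0$ on $K$.

The claim holds at $t=0$, because $\log\cosh r\ge r-1$. If it fails later, then for some $\eta>0$
\[
M:=\sup\Big\{e^{-3t}\big(u(x,t)-V(|x-y|,t)\big)-\frac{\eta}{t_*-t}\Big\}>0 .
\]
We have $\limsup_{|x|\to\infty}u\le-a$ and $V\to1$ as $r\to\infty$, uniformly for $t\le t_*$. So the supremum is attained at some $(\bar x,\bar y,\bar t)$ with $0<\bar t<t_*$. Put $r=|\bar x-\bar y|$. The function
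\[
\varphi(y,t):=u(y+\bar x-\bar y,t)-V(r,t)-e^{3t}\Big(M+\frac{\eta}{t_*-t}\Big)
\]
has a local maximum on $K$ at $(\bar y,\bar t)$. By \eqref{wsf} and \eqref{eq}, at $(\bar x,\bar t)$ we have
\[
2u(1-u^2)\ge3(u-V)+(1-V^2)/t_*-\n^2u(\nu,\nu).
\]
Moreover, the function $u(\cdot,\bar t)-V(|\cdot-\bar y|,\bar t)$ is smooth and has a maximum at $\bar x$. If $r>0$, this shows that $\nu$ is the radial direction. If $r=0$, the Hessian of $V(|\cdot-\bar y|,\bar t)$ at $\bar x$ is $V_{rr}$ times the identity. In both cases
\[
\n^2u(\nu,\nu)\le V_{rr}=(1-V^2)(\sech^2r-2V\tanh^2r).
\]
Consequently
\[
2u(1-u^2)-2V(1-V^2)\ge3(u-V)+(1-V^2)\big[1/t_*-(1+2V)\sech^2r\big].
\]
The bracket is positive if $V\le-1/2$. If $V>-1/2$, then $\log\cosh r\ge b-2$, so $(1+2V)\sech^2r\le3e^{4-2b}=1/t_*$, and the bracket is again nonnegative. But $u>V$, and the left-hand side is at most $2(u-V)$. This contradiction proves \eqref{claim}.\fine

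\noindent{\it Proof of Theorem \ref{thmMCF}.} Fix a smooth odd nondecreasing function $\Phi_0$ which equals $1$ on $[m/4,\infty)$. For $T=2^j$ large, set
\[
\lambda:=(\log T)^2,\qquad b:=\log T,\qquad a:=\tanh b .
\]
Choose a continuous $\zeta:\R^N\to[0,1]$ which equals $1$ on $B_{T^2/3}$ and vanishes outside $B_{T^2}$. Let $u$ solve \eqref{eq} with datum
\[
u_0:=-a+a\zeta\big(1+\Phi_0(m/2+g_\lambda)\big).
\]
On $B_{T^2/3}$ this equals $a\Phi_0(m/2+g_\lambda)$. Since $a\ge1/2$, the functions $a\Phi_0$ satisfy $(H_0)$ and $(H_1)$ with $J$ and $c_0$ independent of $T$. So Proposition \ref{block} applies, with bias $m/2$.

Outside an event of probability $T^{-10}$, all the $\xi_y$ that affect $g_\lambda$ on $B_{2T^2}$ are bounded by $C\sqrt{\log T}$. In that case $g_\lambda$ has Lipschitz constant at most $C(\log T)^{-3/2}$ on this ball. By the Borel--Cantelli lemma, almost surely both this bound and the conclusion of Proposition \ref{block} hold for all large $j$.

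Let $K$ be as in the statement. Then $\tilde K:=\{(\lambda x,\lambda^2t):(x,t)\in K\}$ is a weak set flow with $\tilde K_0\subset\{g_\lambda\le-m\}$. If $x\in B_{T^2}$ and $\dist(x,\tilde K_0)\le2b+1$, then
\[
g_\lambda(x)\le-m+C(\log T)^{-1/2}\le-3m/4,
\]
and hence $u_0(x)=-a$. So Lemma \ref{comp} applies, with $t_*=\frac13e^{-4}T^2>4T$. It shows that $\tilde K$ misses the cylinder of Proposition \ref{block}, where $u>0$. Thus $K_t\cap B_{\sqrt t}=\emptyset$ for $t\in[2T/\lambda^2,4T/\lambda^2]$. As $j$ runs through the large integers, these intervals cover a half-line.\fine

Applying the theorem to $g$ and to $-g$, with $m=1,\frac12,\frac13,\dots$, we obtain the following.

\begin{corollary}
Under the same assumptions, almost surely every continuous viscosity solution $U$ of the level-set equation with $U(\cdot,0)=g$ satisfies $\sup_{|x|\le\sqrt t}|U(x,t)|\to0$ as $t\to\infty$.
\end{corollary}

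\section{Coarsening without bias}\label{zero}

We conclude with the case $m=0$. Let $Q=[0,1]^N$, and define
\[
\mathbf e(t):=\Ex\,\mu^\e_t(Q),\qquad\mathbf k(t):=\Ex\int_Q\big(1-(u^\e)^2\big)^4\,|\n^2\artanh u^\e|^2\,dx .
\]
For a transition layer of the form $\tanh(d/\e)$, with $d$ a signed distance, these correspond to multiples of the area and of the integral of the squared second fundamental form, per unit volume.

\begin{theorem}\label{thmzero}
Let $N\ge2$, $\e>0$ and $m=0$, and assume $(H_0)$ and $(H_1)$. Then there is $C>0$ such that the following statements hold.

\noindent$(i)$ For large $T$,
\[
\mathbf e(T)\le\frac C{\log T},\qquad\frac1T\int_T^{2T}\mathbf k(t)\,dt\le C\,\frac{\log T}T\,\big(\mathbf e(T)+T^{-2}\big).
\]
$(ii)$ As $t\to\infty$, the law of $u^\e(\cdot,t)$ converges to $\frac12(\delta_1+\delta_{-1})$, for the topology of locally uniform convergence.

\noindent$(iii)$ Almost surely, for every $x$,
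\[
\liminf_{t\to\infty}u^\e(x,t)=-1,\qquad\limsup_{t\to\infty}u^\e(x,t)=1 .
\]
$(iv)$ $\displaystyle\int_1^\infty t^{-1/2}\,\mathbf e(t)\,dt=\infty$.
\end{theorem}

\noindent{\it Proof.} We use the rescaled variables, in which $Q$ becomes a cell of side $\lambda=1/\e$. Since $\lambda$ is fixed, $\Lambda\le C\log T$.

$(i)$ Consider first the periodic solution, on the event $\Omega_T$. At a time in the set \eqref{good} we have $\cR\le C\delta T^{N/2}$. Apply \eqref{band} with $\ell=\frac1{10}\log T$ and $\beta\le1/\ell$. Together with \eqref{en}, this gives
\[
\cE(2T)\le CT^{N/2}\big(1/\ell+e^{4\ell}\delta\big)\le CT^{N/2}/\log T .
\]
By \eqref{curv1} we also have
\[
\int_T^{2T}\!\!\int\omega h^4|\n^2z|^2\le C\log T\,\big(\cE(T)+1/T\big).
\]
Both $E$ and $h^4|\n^2z|^2=|h\n^2u+2u\n u\otimes\n u|^2$ are polynomials in $u,\n u,\n^2u$. So they are bounded for $t\ge1$, also outside $\Omega_T$. Now take expectations. By stationarity, the expected integral of either quantity against $\omega$ is comparable to $T^{N/2}$ times its expected integral over one cell. Lemma \ref{basic}$(ii)$ replaces the periodic solution by the original one, with an error $Ce^{-T}$. Since $N\ge2$, both estimates follow.

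$(ii)$ By $(i)$ and the Lipschitz bound, $\sup_{B_R}(1-u^2)\to0$ in probability for each $R$. So, with probability tending to one, $u(\cdot,t)$ is uniformly close on $B_R$ to $1$ or to $-1$. The two cases are equally likely by symmetry.

$(iii)$ Let $A_x$ be the event that $\liminf_{t\to\infty}u(x,t)=-1$. By $(ii)$ and Fatou's lemma, $\Pb(A_0)\ge1/2$. By Lemma \ref{basic}$(i)$, the event $A_x$ does not depend on $x$. It is therefore invariant under the shifts of $(\xi_y)$, which are ergodic, and so it has probability one. The upper limit is treated in the same way.

$(iv)$ This is an interpolation argument in the spirit of \cite{KO}. By stationarity, $\frac d{dt}\Ex\int_QE=-\Ex\int_Qu_t^2$, so $\mathbf e$ is nonincreasing. Since $h^2\le2E$, the Cauchy--Schwarz inequality gives
\[
\Ex\int_T^{2T}\!\!\int_Q\big|\pa_t(u-u^3/3)\big|\le C\sqrt T\,\mathbf e(T).
\]
If the integral in $(iv)$ were finite, the right-hand side would be summable over $T=2^j$. Then, almost surely, $u(x,t)$ would converge as $t\to\infty$ for a.e.\ $x\in Q$. This contradicts $(iii)$.\fine

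\end{document}
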